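\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}

\begin{document}

\title{Forcing Local Maxima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed $3$-manifold $M$ which embeds smoothly in $\R^4$, but never so that the fourth coordinate is a Morse function with a single local maximum, and never with an unknotted Heegaard surface as its middle level. The reason is that $\pi_1M$ always fails to generate the fundamental group of one complementary region. Thus Fox's re-embedding theorem fails in dimension four. The same construction gives a link in $S^3$ whose slice Euler characteristic exceeds its ribbon Euler characteristic.
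\end{abstract}

\maketitle

\section{Introduction}

The usual recipes for placing a closed $3$-manifold $M$ in $\R^4\subset S^4$ leave complementary regions built from handles of index at most $2$. An example is $0$-surgery on a union of two ribbon links, performed on opposite sides of $S^3$ (see \cite[\S2]{BB}). For such an embedding $\pi_1M$ maps onto the fundamental groups of both regions; following Hillman \cite{Hillman}, we call an embedding with this property \emph{bi-epic}. It is easy to spoil a given embedding by knotting it. The question is whether a manifold which embeds at all has \emph{some} bi-epic embedding. This is the slice--ribbon problem for hypersurfaces.

The question matters for any approach to embeddability through Heegaard splittings. Agol and Freedman \cite{AF19} obstruct a prescribed splitting $M=X\cup_\Sigma Y$ from being induced by the fourth coordinate, and ask for an obstruction which does not depend on that choice. The level surface $\Sigma\subset\R^3$ may be knotted, and they deal with this by Fox's re-embedding theorem \cite{Fox}. In \cite{AF15} they show that an embedding with a single local maximum can be isotoped so that all its generic levels are unknotted. This describes embeddability in terms of Goeritz groups, provided one may first sum $M$ with copies of $S^1\times S^2$. We show that this stabilization cannot be avoided. Our obstruction applies to all embeddings and all Morse functions at once.

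\medskip
\noindent{\bf Theorem 4.1.} \emph{There is a closed connected $3$-manifold $M$ which embeds smoothly in $\R^4$ and has no bi-epic smooth embedding in any homology $4$-sphere. Moreover:}
\begin{enumerate}
\item[(a)] \emph{whenever the fourth coordinate of an embedding $M\hookrightarrow\R^4$ is a Morse function, it has at least two local maxima;}
\item[(b)] \emph{whenever it induces a Heegaard splitting, with Heegaard surface $\Sigma\subset\R^3\times0$, the surface $\Sigma$ is not a Heegaard surface of $S^3$;}
\item[(c)] \emph{$M$ bounds a compact $4$-manifold $A\subset S^4$ which cannot be re-embedded in $S^4$ with complement built from handles of index $\le2$.}
\end{enumerate}
\medskip

The method also applies in codimension two. For an oriented link $L\subset S^3$, let $\chi_s(L)$ be the largest Euler characteristic of a smooth oriented surface in $B^4$ with boundary $L$ and no closed components. Let $\chi_r(L)$ be the same maximum over \emph{ribbon} surfaces, those on which the radius has no interior local maximum (see \cite{Rudolph}). The equality $\chi_s=\chi_r$ is the natural extension of the slice--ribbon conjecture from disks to arbitrary surfaces. It is false.

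\medskip
\noindent{\bf Theorem 4.2.} \emph{For each $n\ge1$ there is an oriented link $L_n$ of $7n$ components with $\chi_s(L_n)=n$ and $\chi_r(L_n)\le0$.}
\medskip

We know of no earlier example of either phenomenon. The closest is that $\Sigma(2,3,7)$ bounds a rational homology ball \cite{FS} but none without $3$-handles. That is detected by first homology, whereas $H_1(M)$ always maps onto the homology of a complementary region. Our theorems do not settle the slice--ribbon conjecture for disks, or the equality of slice and ribbon genus for knots. Nor do they separate $\R^4$ from other homotopy balls, the long-term aim of \cite{AF19}; for homology spheres as targets, see \cite{McD}.

Both proofs rest on an equation in a group. The equation $c^2xc^{-1}y=1$ has a solution $c$ in every nilpotent quotient of the free group on $x,y$, but not in the free group itself. Such equations underlie Levine's algebraic closure \cite{Levine}, and it is classical that they can be solved in the interior of a $4$-manifold without changing its homology. The new step is to make the \emph{boundary} force a solution to exist, while keeping the solution outside the subgroup which the boundary carries.The other tools are standard. They are Stallings' theorem \cite{Stallings}, and signatures of prime-power covers under infection, as in \cite{CG,GL,COT,Cha}. The proof of Theorem 4.2 needs no signatures and may be read first.

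\section{Ambient Morse Theory and Covers}

We first relate the fourth coordinate to the fundamental groups of the two regions. As in \cite{AF19}, an embedding \emph{induces} a Heegaard splitting if its critical points of index $0,1$ lie below level $0$ and those of index $2,3$ lie above.

\begin{lemma}\label{morse}
Let $M\subset\R^4$ be closed and connected, with Morse fourth coordinate. The embedding is bi-epic if there is only one local maximum, or if it induces a Heegaard splitting whose surface $\Sigma$ is also a Heegaard surface of $S^3$.
\end{lemma}

\begin{proof}
Regard $M$ as lying in $S^3\times\R\subset S^4$. Passing a critical point of index $i$ attaches an $i$-handle to the region just above that point, and does not change the other region. The outer region also has a $0$-handle and a $4$-handle, at the poles.

If there is one local maximum, it gives the only $3$-handle, which cancels the $4$-handle. Upside down, each region is then built on $M$ from handles of index $\ge2$.

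In the second case, each region is built on its middle slice, upwards and downwards, from handles of index $\ge2$. That slice is a handlebody, whose group is generated by $\pi_1\Sigma$.
\end{proof}

Likewise, if $S\subset B^4$ is a ribbon surface, then $\pi_1(S^3\setminus\partial S)\to\pi_1(B^4\setminus S)$ is onto. Any union of components of $S$ is again ribbon.

Let $Q$ be a finite $2$-group. All composition factors of the module $\F[Q]$ are trivial. So for a $Q$-cover of a pair of finite complexes,
\begin{equation}\label{smith}
\dim H_i(\tilde X,\tilde Y;\Q)\le\dim H_i(\tilde X,\tilde Y;\F)\le|Q|\dim H_i(X,Y;\F).
\end{equation}

\begin{lemma}\label{stall}
Let $Y\to X$ be a map of finite connected complexes which is bijective on $H_1(\,\cdot\,;\F)$ and surjective on $H_2(\,\cdot\,;\F)$. Then every homomorphism from $\pi_1Y$ to a finite $2$-group $Q$ factors through $\pi_1X$. For any $Q$-cover of $X$, the map $\tilde Y\to\tilde X$ is bijective on $H_1(\,\cdot\,;\Q)$ and surjective on $H_2(\,\cdot\,;\Q)$.
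\end{lemma}

\begin{proof}
The first statement is the mod $2$ form of Stallings' theorem \cite{Stallings}. The second follows from \eqref{smith} applied to the mapping cylinder.
\end{proof}

\begin{nota}
Given a surjection $q:\pi_1X\to Q$ and $u\in\ker q$, we write $\langle u\rangle$ for the class of $u$ in $H_1(\tilde X;\Q)$. The group $Q$ acts by $q(g)\langle u\rangle=\langle gug^{-1}\rangle$. With $[g,u]=gug^{-1}u^{-1}$, we have $\langle[g,u]\rangle=(q(g)-1)\langle u\rangle$.
\end{nota}

\section{Two Constructions}

\subsection{Polygons}\label{poly}
Let $W$ be a compact oriented $4$-manifold, and let $c$ be a properly embedded arc from the base point $o$ to a point $o'$. Fix a path from $o$ to $o'$ in $\partial W$. We use it to regard any path with ends in $\{o,o'\}$ as a based loop.

A \emph{polygon} is a map to $W$ of a disk $D$ whose sides are alternately \emph{long} and \emph{short}. Each long side maps diffeomorphically onto $c$, and each short side maps into $\partial W$. Away from the long sides the map is a proper embedding in $W\setminus c$. The boundary spells a word
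\[
r_D(c)=c^{\epsilon_1}s_1\cdots c^{\epsilon_n}s_n,\qquad \epsilon_k=\pm1,\quad s_k\in\pi_1\partial W.
\]
Suppose we have finitely many polygons, disjoint away from $c$, whose sheets meet $c$ in distinct directions.

In each $D$ choose small concentric disks $D'\subset D''$, with a tubular neighborhood $D''\times\R^2$. Let $\kappa\subset\R^2$ be an oriented round circle through $0$. Let $\beta$ be a short arc which crosses $\kappa$ once and misses $0$. Then
\[
Z_D=\partial(D''\times\beta)
\]
is a $2$-sphere, disjoint from $D$ and from the torus $\partial D'\times\kappa$.

Join the midpoints of the short sides to points $b\in\partial D'$ by disjoint radial arcs. A radial arc together with its circle $b\times\kappa$ is a \emph{lasso}. To \emph{fill} the lasso is to add the disk in $b\times\R^2$ bounded by the circle. This disk meets $Z_D$ once, transversely.

Fill at least one lasso of each polygon. Remove from $W$ a thin neighborhood of all the lassos, filling disks and spheres $Z_D$, and call the result $W^*$. In $\partial W^*$ a filled lasso represents a meridian of $Z_D$.

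The radial arcs cut $D\setminus D'$ into rectangles, one for each long side. A rectangle, together with the part of $\partial D'\times\kappa$ over its inner edge, is the product of a lasso-shaped graph with an interval parallel to $c$. These products are joined along $c$ and are otherwise disjoint in $W^*$. Thickening their union gives
\[
V\times[0,1]\subset W^*,\qquad V\times\{0,1\}\subset\partial W^*,
\]
where $V$ is a handlebody with one free generator for each long side.

For $u\in\pi_1V$, write $u$ and $u'$ for its images in $\pi_1\partial W^*$ at the ends $o$ and $o'$. Let $p_k$ be the generator for the $k$th long side of $D$. Put $(p_k^-,p_k^+)=(p_k,p_k')$ if $\epsilon_k=1$, and $(p_k^-,p_k^+)=(p_k',p_k)$ if $\epsilon_k=-1$. The loops $p_k^+$ and $p_{k+1}^-$ run around the same lasso, which they reach from the two ends of $s_k$. Hence
\begin{equation}\label{chain}
p_k^+=s_k\,p_{k+1}^-\,s_k^{-1}\quad\text{in }\pi_1\partial W^*,\qquad k\in\Z/n.
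\end{equation}
The purpose of the construction is this. If a single element $\bar c$ satisfies $p_k=\bar c\,p_k'\,\bar c^{-1}$ for all $k$, then $r_D(\bar c)$ commutes with $p_1^-$.

\subsection{The link}\label{link}
Take two standard disks in $B^4$, bounding an unlink with meridians $x,y$. Form the interior connected sum with $S^1\times S^3$, away from the disks. Let $c$ be an arc which runs once around $S^1$. Choose short sides in the complement of the unlink so as to spell
\[
r(c)=c\cdot1\cdot c\cdot x\cdot c^{-1}\cdot y .
\]
Push this closed path into the interior, in three distinct directions along $c$. It sweeps out an annulus which ends on an embedded loop. Surger that loop, with a framing for which the annulus caps off. This produces a polygon $D$.

If the two disks are ignored, the loop is homotopic, hence isotopic, to $S^1\times\mathrm{pt}$. So the surgery returns $B^4$. Let $W$ be the exterior of the two disks in this ball.

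Apply \S\ref{poly}, filling all three lassos. Removing the filled lassos from $B^4$ leaves a $4$-ball and punctures $Z_D$ three times. We obtain a five-component unlink which bounds two disks and a pair of pants. We name its components by their meridians $x,y,z_1,z_2,z_3$, where $z_k$ belongs to the side $s_k$.

For $N\ge1$, choose a knot $\gamma\subset V$ representing $(p_1p_2^2p_3^4)^N$, and add the annulus $\gamma\times[0,1]$. Let $L(N)$ be the resulting oriented link of seven components. It bounds the disjoint union of
\begin{equation}\label{type}
\text{disks on $x$ and $y$, \ pants on $z_1,z_2,z_3$, \ an annulus on $\gamma,-\gamma'$.}
\end{equation}
This surface has Euler characteristic $1$.

\subsection{The $3$-manifold}\label{mfd}
Take solid torus neighborhoods $U_1,U_2$ of the components of a Hopf link. Join them by an annulus in their complement, whose ends wind twice along $U_1$ and three times along $U_2$. Add a small trivial handle to the annulus, obtaining a surface $P$. Put
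\[
C=U_1\cup(P\times[-1,1])\cup U_2\subset S^3,\qquad F=\partial C.
\]
The complement of $C$ is a solid torus with two $1$-handles attached. Let $x_1,x_2,x_3\subset F$ bound a system of meridian disks for it. These curves form a basis of $H_1(C)$. By Lemma \ref{C} in the Appendix, $\pi_1F$ injects into $\pi_1C$, and $\pi_1C$ is residually a finite $2$-group.

Let $c=\mathrm{pt}\times[-1,1]\subset P\times[-1,1]$. Drilling out $c$ leaves $U_1$ and $U_2$ joined by $1$-handles, a handlebody of genus $4$. A system of meridian disks for it gives four polygons, each with at least one long side because $F$ is incompressible. We have
\begin{equation}\label{pres}
\pi_1C=\bigl(\pi_1F*\langle c\rangle\bigr)\big/\bigl(r_{D_1}(c),\dots,r_{D_4}(c)\bigr).
\end{equation}

Place $C$, and the disks bounded by the $x_i$, in an open half-space. Spin about its boundary plane to obtain $W=C\times S^1\subset S^4$. Let $t$ denote the circle factor. Spinning arcs from $F$ to the plane shows that any finite set of fibers in $F\times S^1$, chosen off the curves $x_i$, bounds disjoint disks outside $W$. These can be chosen to miss the disks bounded by the $x_i$.

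Apply \S\ref{poly} to the four polygons in $C\times1$, filling exactly one lasso of each. Call the resulting meridians $z_1,\dots,z_4$. Include the annulus $c\times S^1$ in the product $V\times[0,1]$, so that $\pi_1V$ has a further free generator $t$, with $t'=t$. Finally, drill out $23$ small trivial arcs near the boundary. This creates loops $e_1,\dots,e_{23}$ which bound disjoint disks in what remains. We now have
\[
S^4=A_0\cup_{M_0}B_0,\qquad B_0\subset W^*,\qquad M_0=(F\times S^1)\,\#\,(\#\,S^1\times S^2).
\]
The group $\pi_1M_0$ is the free product of $\pi_1F\times\langle t\rangle$ and the free group on the lassos and the $e_i$. The eight curves of
\[
\mathcal M=\{t,x_1,x_2,x_3,z_1,\dots,z_4\}
\]
bound disjoint disks in $A_0$.

We next choose disjoint $2$-spheres $S_j\subset S^4$, transverse to $M_0$, of two kinds.

\emph{First kind.} Number the generators for all the long sides $p_1,\dots,p_r$, and consider the elements
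\begin{equation}\label{tests}
[t,p_k],\qquad [p_k,[t,p_k]]\quad(1\le k\le r),\qquad \prod_{k=1}^r[t,p_k]^{3^k}
\end{equation}
of $\pi_1V$. Each is a product of conjugates of $t^{\pm1}$. Represent each by a knot $\gamma_j\subset V$, made by joining parallel fibers to a small disk with bands. Take all these fibers and bands to be disjoint. Both ends of the annulus $\gamma_j\times[0,1]\subset B_0$ then bound disks in $A_0$, made from the bands and the disks on the fibers. This gives a sphere $S_j$ which meets $M_0$ in $\gamma_j\cup\gamma_j'$.

\emph{Second kind.} For each $m\in\mathcal M$ and each $e_i$, take new parallel copies of these two curves and of their disks. Bring the curves together along an arc in $M_0$. Plumb annuli on them, framed by the disks, to obtain a punctured torus in $M_0$. Its boundary $\gamma_j$ is a commutator of conjugates of $m$ and $e_i$. Compressing the torus along either disk shows that $\gamma_j$ bounds a disk in $A_0$ and a disk in $B_0$. Their union is $S_j$. For these spheres we put $\gamma_j'=1$.

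For a prime $\ell$, the twist knot with Alexander polynomial $\ell\tau^2-(2\ell-1)\tau+\ell$ has roots $\omega^{\pm1}$ on the unit circle. Its Levine--Tristram signature is $0$ on the arc between them which contains $1$, and $\pm2$ on the other arc. Give each $S_j$ its own prime $\ell_j$, with root $\omega_j$. Since $\omega_j+\omega_j^{-1}=2-1/\ell_j$, the number $\omega_j$ has nonzero valuation exactly at the places above $\ell_j$. Therefore
\begin{equation}\label{indep}
\omega_i^a=\omega_j^b,\ a\ne0\quad\Longrightarrow\quad i=j,\ a=b.
\end{equation}

For each of the $2r+1$ spheres of the first kind, let $K_j$ be its twist knot. For the second kind, let $K_j$ be the sum of $N$ copies of its twist knot, where
\begin{equation}\label{big}
N>b_1(M_0)+2(2r+1).
\end{equation}

To \emph{infect} along a curve by a knot $K$ is to replace a solid torus around the curve by the exterior $E(K)$. The meridian of $K$ becomes parallel to the curve, and the longitude of $K$ becomes its meridian. Define $M$ by infecting $M_0$ by $K_j$ along each circle of $S_j\cap M_0$, as in Lemma \ref{embed}. By that lemma, \emph{$M$ embeds smoothly in $S^4$}.

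Collapsing the knot exteriors to solid tori gives a degree one map $f:M\to M_0$, which is an isomorphism on homology. Let $\alpha$ be a unitary representation of $\pi_1M_0$ with finite image. By Lemma \ref{rho},
\begin{equation}\label{sig}
\rho(M,\alpha f_*)=\sum_j\bigl(\sigma_j(\alpha\gamma_j)-\sigma_j(\alpha\gamma_j')\bigr).
\end{equation}
Here $\sigma_j$ of a unitary matrix is the sum, over its eigenvalues, of the signature function of $K_j$, up to a sign depending only on $j$. We choose the handedness of each $K_j$ so that $\sigma_j\ge0$.

\section{Two Obstructions}

\begin{proof}[Proof of Theorem 4.1]
Suppose that $M$ divides a homology $4$-sphere into regions $A'$ and $B'$. With any coefficients,
\begin{equation}\label{mv}
H_i(M)\cong H_i(A')\oplus H_i(B'),\qquad i=1,2.
\end{equation}
In particular both regions have zero intersection form.

For either region $R$, let $X_R$ be its union with the mapping cylinder of $f$. Then $X_R$ contains $M_0$. The maps $R\to X_R$ and $M\to M_0$ are homology equivalences. By \eqref{smith}, they remain rational homology equivalences in every cover of $X_R$ whose group is a finite $2$-group.

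\smallskip
\emph{Step 1: after naming the regions suitably, the elements of $\mathcal M$ are independent in $H_1(B';\F)$.}

By \eqref{mv}, the $e_i$ span a space of dimension at least $12$ in the mod $2$ homology of one region, say $A'$. The group $H_1(F\times S^1)$ and the $z_i$ together span at most $11$ dimensions. So some $\psi\in H^1(X_{A'};\F)$ vanishes on all of these and has $\psi(e_i)=1$ for some $i$.

Let $\phi\in H^1(X_{A'};\F)$ be arbitrary. The product $\phi\cup\psi$ vanishes on $M_0$, and hence on $X_{A'}$ by \eqref{mv}. So $(\phi,\psi)$ lifts to a homomorphism from $\pi_1X_{A'}$ to the group of unitriangular $3\times3$ matrices over $\F$. Let $\alpha$ be the regular representation of this group, of dimension $8$. By \eqref{smith} and \eqref{aps},
\[
|\rho(M,\alpha f_*)|\le8\,b_1(M_0).
\]

In \eqref{sig}, each sphere of the first kind contributes at least $-16$. A curve of the second kind maps to the center. It contributes $8N$ if its image is nontrivial, and $0$ otherwise. By \eqref{big}, all these images are trivial. For the commutator of $m$ and $e_i$ this says
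\[
0=\phi(m)\psi(e_i)+\phi(e_i)\psi(m)=\phi(m).
\]
Thus $\mathcal M$ dies in $H_1(A';\F)$, and the claim follows from \eqref{mv}.

From now on $X=X_{B'}$. We will show that $\pi_1M\to\pi_1B'$ is not onto.

\smallskip
\emph{Step 2: the sum \eqref{sig} vanishes for every representation $\alpha$ of $\pi_1X$ whose image is a finite $2$-group.}

Map to $M_0$ the complex
\[
Y=\bigl((x_1\vee x_2\vee x_3)\times S^1\bigr)\vee\bigvee S^1\vee\bigvee S^2 .
\]
The circles are $z_1,\dots,z_4$ and any further loops needed to complete $\mathcal M$ to a basis of $H_1(X;\F)$. The spheres are those of the summands $S^1\times S^2$.

Work mod $2$. The map $H_2(M_0)\to H_2(X)$ is onto, and its kernel is Poincar\'e dual to $H^1(X)\subset H^1(M_0)$. The image of $H_2(Y)$ is dual to the annihilator of $t,x_1,x_2,x_3$. By Step 1, these two subspaces span $H^1(M_0)$. So $H_2(Y)\to H_2(X)$ is onto, and Lemma \ref{stall} applies to $Y\to X$.

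In the cover determined by $\alpha$, it follows that $H_2(\tilde M_0;\Q)\to H_2(\tilde X;\Q)$ is onto. Hence so is $H_2(\tilde M;\Q)\to H_2(\tilde B';\Q)$. The twisted intersection form of $B'$ is therefore zero, and $\rho(M,\alpha f_*)=0$ by \eqref{aps}.

\smallskip
\emph{Step 3: let $q:\pi_1X\to Q$ be a surjection to a finite $2$-group. If $\gamma_j,\gamma_j'\in\ker q$, then}
\begin{equation}\label{lifts}
\langle\gamma_j\rangle=\pm g\langle\gamma_j'\rangle\quad\text{\emph{for some} }g\in Q.
\end{equation}

Let $H=H_1(\tilde X;\Z)/\text{torsion}$ and $\mathbb T=\operatorname{Hom}(H,S^1)$. For $\chi\in\mathbb T$, let $\alpha_\chi$ be the representation of $\pi_1X$ induced from the character $\chi$ of $\ker q$. Put
\[
h_i(\chi)=\sigma_i(\alpha_\chi\gamma_i)-\sigma_i(\alpha_\chi\gamma_i').
\]
When $\chi$ has order a power of $2$, the image of $\alpha_\chi$ is a finite $2$-group. So $\sum_ih_i=0$ on a dense subset of $\mathbb T$, by Step 2.

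If $u^d\in\ker q$, then $\alpha_\chi(u^d)$ is diagonal, with entries $\chi(g\langle u^d\rangle)$ for $g\in Q$. Hence $h_i$ is locally constant outside finitely many hypersurfaces $\chi(v)=\omega_i^a$, with $v\ne0$ and $a\ne0$.

Suppose that such a hypersurface shares a component with $\chi(w)=\omega_j^b$. Then $kv=lw$ for some nonzero integers $k,l$, and $\omega_i^{ak}=\omega_j^{bl}$. By \eqref{indep}, $i=j$ and $ak=bl$. So at a generic point of one of these components at most one $h_i$ can jump. Since the sum vanishes, none does.

Now put $v=\langle\gamma_j\rangle$ and $v'=\langle\gamma_j'\rangle$, so that
\[
h_j(\chi)=\sum_{g\in Q}\sigma_j(\chi(gv))-\sum_{g\in Q}\sigma_j(\chi(gv')).
\]
Suppose $v\ne0$, and cross $\chi(v)=\omega_j$ at a generic point. By the last paragraph, the terms which jump are exactly those with $gv=\pm v$ or $gv'=\pm v$. Each of them equals $\sigma_j(\chi(v))$, since $\sigma_j(\bar\zeta)=\sigma_j(\zeta)$. The first sum has such a term, so the second must have one too. This gives \eqref{lifts}. The case $v'\neq0$ is symmetric, and the case $v=v'=0$ is trivial.

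\smallskip
\emph{Step 4: solving the equations.}

Let $\eta:\pi_1C\to Q_0$ be any surjection to a finite $2$-group, and put $Q=Q_0\times\Z/4$. Define $q$ on $\pi_1Y$ by sending $x_i$ to $\eta(x_i)$, $t$ to a generator of $\Z/4$, and the other circles to $1$. This is onto, because the $x_i$ generate $H_1(C)$.

By Lemma \ref{stall}, $q$ extends to $\pi_1X$, and the classes $g\langle z_i\rangle$, for $g\in Q$ and $1\le i\le4$, are linearly independent. We also write $t$ for $q(t)$. It is central in $Q$, so all curves of the first kind lie in $\ker q$.

Apply \eqref{lifts} to the curve of the second kind built from $z_1$ and $e_i$. It shows that a conjugate of $q(e_i)$ fixes $\langle z_1\rangle$. Hence $q(e_i)=1$.

For $u\in\pi_1M_0$, put $v(u)=\langle[t,u]\rangle$. Since $t$ commutes with $\pi_1F$,
\begin{equation}\label{equi}
v(sus^{-1})=q(s)v(u)\qquad(s\in\pi_1F).
\end{equation}
Call $u$ \emph{good} if $q(u)=1$ and $v(u)=\pm g(t-1)\langle z_i\rangle$ for some $g$ and $i$. A vector of this form has coordinates in $\{0,\pm1\}$. Because $t^2\neq1$, only the identity of $Q$ carries it to plus or minus itself.

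The filled lassos are good. Suppose that $p_k^-$ is good. Applying \eqref{lifts} to the curve $[t,p_k]$ shows that $v(p_k^+)$ has the required form. Applying it to $[p_k,[t,p_k]]$ gives
\[
(q(p_k^+)-1)\,v(p_k^+)=\pm g\,(q(p_k^-)-1)\,v(p_k^-)=0 .
\]
So $q(p_k^+)=1$, and $p_k^+$ is good. By \eqref{chain} and \eqref{equi}, $p_{k+1}^-$ is good too. Going around each polygon, we find that all $p_k$ and $p_k'$ are good. In particular $q$ kills every lasso.

The last curve in \eqref{tests} now gives one element $\bar c\in Q$ and one sign $\varepsilon$ with
\[
\sum_k3^kv(p_k)=\varepsilon\bar c\sum_k3^kv(p_k').
\]
Expansions in base $3$ with digits $0,\pm1$ are unique. Comparing coordinates, we get $v(p_k)=\varepsilon\bar c\,v(p_k')$ for every $k$. Around a polygon $D$ we therefore have
\[
v(p_k^-)=\pm\bar c^{\,\epsilon_k}v(p_k^+)=\pm\bar c^{\,\epsilon_k}q(s_k)\,v(p_{k+1}^-).
\]
So $r_D(\bar c)$ carries $v(p_1^-)$ to $\pm v(p_1^-)$, and $r_D(\bar c)=1$ in $Q$. By \eqref{pres}, the restriction of $q$ to $\pi_1F$ extends to $\pi_1C$.

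Let $\eta'$ be the $Q_0$-component of this extension. The image of $(\eta,\eta')$ in $Q_0\times Q_0$ is nilpotent, so it is generated by the images of the $x_i$. These lie in the diagonal. Hence $\eta'=\eta$.

\smallskip
\emph{Step 5: conclusion.}

Let $\mathrm{pr}:\pi_1M_0\to\pi_1F$ be the projection which kills $t$, the lassos and the $e_i$. Step 4 shows that $\eta\circ\mathrm{pr}$ extends to $\pi_1X$, for every $\eta$. By Lemma \ref{C}, the maps $\eta$ separate the elements of $\pi_1F$. So the kernel of $\pi_1M_0\to\pi_1X$ lies in the kernel of $\mathrm{pr}$.

Suppose that $\pi_1M\to\pi_1B'$ is onto. Then so is $\pi_1M_0\to\pi_1X$, and $\mathrm{pr}$ factors through $\pi_1X$. Pull back to $X$ two classes $\phi,\psi\in H^1(F;\F)$ whose product is nonzero. By Step 1 there is $\tau\in H^1(X;\F)$ with $\tau(t)=1$. Then $\tau\cup\phi\cup\psi$ is nonzero on $[M_0]$. But $[M_0]=0$ in $H_3(X)$, since $M=\partial B'$. This contradiction shows that no embedding is bi-epic.

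Parts (a) and (b) follow from Lemma \ref{morse}. For (c), let $A$ be the region of the embedding of \S\ref{mfd} in which $t$ bounds a disk. In any re-embedding of $A$, the region $B'$ of Step 1 is the complement of $A$. If it were built from handles of index $\le2$, then $\pi_1M\to\pi_1B'$ would be onto.
\end{proof}

\begin{proof}[Proof of Theorem 4.2]
We first show that $L(N)$ bounds no ribbon surface of the form \eqref{type}. Suppose it does. Let $X$ be the exterior of the two disks and the pair of pants.

The group $H_1(X)$ has basis $x,y,z_1$. By Alexander duality, $H_2(X)$ is generated by tori around the boundary circles of the pants. In the complement of the unlink these tori are homologous to spheres. So Lemma \ref{stall} applies to a wedge $Y$ of the circles $x,y,z_1$ and some spheres.

The group of the complement of the two disks alone is generated by $x$ and $y$, because the disks are ribbon. This complement has the homology of $x\vee y$. By Lemma \ref{stall}, and since free groups are residually finite $2$-groups, there is no relation between $x$ and $y$. So filling in the pants gives a homomorphism from $\pi_1X$ onto the free group $\Phi$ on $x,y$.

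The annulus lies in $X$, so $\gamma=\bar c\,\gamma'\bar c^{-1}$ for some $\bar c\in\pi_1X$. Let $q:\pi_1X\to\Phi\to Q$ be any surjection to a finite $2$-group. The classes $g\langle z_1\rangle$ are independent, by Lemma \ref{stall}. Each $p_k$ and $p_k'$ is a positive meridian of the pants, so its class is one of these. We have
\[
\langle p_1\rangle+2\langle p_2\rangle+4\langle p_3\rangle
=q(\bar c)\bigl(\langle p_1'\rangle+2\langle p_2'\rangle+4\langle p_3'\rangle\bigr).
\]
By uniqueness of binary expansions, $\langle p_k\rangle=q(\bar c)\langle p_k'\rangle$ for each $k$.

The relations \eqref{chain} hold in the complement of the unlink. They show that $q(r(\bar c))$ fixes $\langle p_1\rangle$, and so is trivial. This holds for all $Q$. Hence the image $c$ of $\bar c$ in $\Phi$ satisfies
\[
c^2xc^{-1}y=1 .
\]
Now send $x$ and $y$ to distinct transpositions in the symmetric group on three letters. The equation forces $c$ to be even. Then $c^2xc^{-1}=c^3x=x$, so $xy=1$, a contradiction.

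It remains to exclude surfaces of other shapes. Each $p_k$ and $p_k'$ is homologous, within its own end of $V\times[0,1]$, to a small meridian circle. So the only nonzero linking numbers in $L(N)$ are
\[
\operatorname{lk}(\gamma,z_1)=2N,\quad \operatorname{lk}(\gamma,z_3)=5N,\quad
\operatorname{lk}(-\gamma',z_1)=-N,\quad \operatorname{lk}(-\gamma',z_2)=-6N.
\]
Call the four boundaries in \eqref{type} \emph{blocks}. Divide $L(N)$ into two sublinks, with linking number $Nd$.
\begin{itemize}
\item If $\gamma$ and $-\gamma'$ are separated, then $d\in\{\pm1,\pm2,\pm4,\pm7\}$.
\item If they are not, then $d$ is the sum of a subset of $\{1,-6,5\}$, with one term for each $z_k$ on the other side.
\end{itemize}
So $|d|\le7$, and $d=0$ only if both sublinks are unions of blocks.

Let $L_n$ be the split union of $L(1),L(8),\dots,L(8^{n-1})$. It bounds a surface with $\chi=n$. Let $S$ be any oriented surface with boundary $L_n$ and no closed components. The boundary of a component of $S$ has linking number zero with the rest of $L_n$. This linking number is $\sum8^id_i$ with $|d_i|\le7$, so every $d_i$ is zero. Thus each component of $S$ bounds a union of blocks.

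If a component bounds $b$ blocks and has genus $g$, give it the weight $2(b-1)+2g$. There are $4n$ blocks and $7n$ boundary circles, so the weights sum to $n-\chi(S)$. This proves $\chi_s(L_n)=n$.

If $S$ is ribbon, then by the first part each of the $n$ sublinks $L(8^i)$ has a block on a component of positive weight. A component of positive weight has weight at least $b$. So the weights sum to at least $n$, and $\chi(S)\le0$.
\end{proof}

\section{Appendix}

We collect here the standard facts used in \S\ref{mfd}, with proofs in the form we need.

\begin{lemma}\label{embed}
Let a $2$-sphere $S\subset S^4$ meet a hypersurface $M_0$ transversely in one or two circles, and let $K$ be a knot. Then $M_0$ can be changed, within a tubular neighborhood of $S$, to an embedded copy of its infection by $K$ along these circles. If there are two circles, the two copies of $E(K)$ have opposite orientations.
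\end{lemma}

\begin{proof}
Choose the neighborhood $S\times D^2$ to meet $M_0$ in $(S\cap M_0)\times D^2$.

In another copy of $S^4$, place $K$ in the equatorial $S^3$, with the Seifert framing and the normal to $S^3$. It is isotopic in $S^4$ to the unknot, framed in the same way. Indeed, a crossing change is realized by an isotopy which alters the framing by two full twists, and these vanish in $\pi_1SO(3)$.

So the exterior of $K$ in $S^4$ is $S^2\times D^2$, by a diffeomorphism which respects the product structure $S^2\times K$ on the boundary. This exterior contains $E(K)$, with boundary $(\text{equator})\times K$. Replace the solid tori by this copy of $E(K)$, or by two parallel copies, which cobound $E(K)\times I$.
\end{proof}

We write $\rho(M,\alpha)$ for the invariant of Atiyah, Patodi and Singer \cite{APS}. If an $n$-dimensional unitary representation $\alpha$ extends over a compact oriented $4$-manifold $W$ with $\partial W=M$, then
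\begin{equation}\label{aps}
\rho(M,\alpha)=\operatorname{sign}_\alpha W-n\operatorname{sign}W .
\end{equation}
The invariant is additive under connected sum. Let $S^3_0(K)$ be $0$-surgery on $K$, and send the meridian to a root of unity $\zeta$. Then $\rho$ is the Levine--Tristram signature $\sigma_K(\zeta)$, up to a universal sign \cite{CG}.

\begin{lemma}\label{rho}
Formula \eqref{sig} holds.
\end{lemma}

\begin{proof}
We use the cobordism of \cite{COT}. Glue $M_0\times I$ to $S^3_0(K)\times I$ by identifying a neighborhood of the infection curve with the surgery solid torus. The new boundary component is the infected manifold.

The representation $\alpha$ extends by way of the retraction of $S^3_0(K)$ to that solid torus. The retraction also shows that the twisted $H_1$ of the solid torus injects into that of $S^3_0(K)$. By Mayer--Vietoris, all second homology of the cobordism, twisted or not, comes from its boundary. So infection along $\gamma$ changes $\rho$ by $\pm\sum\sigma_K(\zeta)$, summed over the eigenvalues $\zeta$ of $\alpha(\gamma)$. The sign is given by the orientation of $E(K)$.

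It remains to see that $\rho(M_0,\alpha)=0$. Each $S^1\times S^2$ bounds $S^1\times B^3$. The group $G=\alpha(\pi_1F)$ is finite, so some multiple of $F\to BG$ bounds a $3$-manifold $R\to BG$. Split $\alpha$ on $R\times S^1$ into eigenspaces of $t$. For an eigenvalue other than $1$, the twisted homology vanishes. For the eigenvalue $1$, reflection of $S^1$ preserves the coefficients and reverses orientation. So all the signatures vanish.
\end{proof}

\begin{lemma}\label{C}
The surface $F$ is incompressible in $C$, and $\pi_1C$ is residually a finite $2$-group.
\end{lemma}

\begin{proof}
The two annuli $\partial P\times[-1,1]$ are incompressible. Choose a compressing disk for $F$ which meets them minimally, and hence in spanning arcs. It must meet them, because $F$ is incompressible within each of the three pieces.

An outermost arc cuts off a disk in one piece whose boundary crosses the annuli exactly once. This is impossible in $U_1$ or $U_2$, where the annuli wind $2$ and $3$ times. It is impossible in $P\times[-1,1]$, where the annuli separate the top from the bottom. So $F$ is incompressible, and $\pi_1F$ injects by the loop theorem.

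We have $\pi_1C=\langle a,b,u,v\mid a^2=w\rangle$, where $w=b^3[u,v]$. This is an amalgam of $\langle a\rangle$ with the free group $\Phi$ on $b,u,v$. Since $w$ is not a proper power, no element of $\Phi\setminus\langle w\rangle$ commutes with $w$.

Write a nontrivial element of $\pi_1C$ in reduced form. Choose a finite $2$-group quotient $\bar\Phi$ in which $w$ has large order $d$ and commutes with none of the syllables from $\Phi\setminus\langle w\rangle$. The element then survives in $\bar\Phi*_{\Z/d}\Z/2d$. By Higman's theorem \cite{Higman}, an amalgam of finite $2$-groups over a cyclic subgroup is residually a finite $2$-group.
\end{proof}

\end{document}
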